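\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[Simplicity of eigenvalues for arbitrary bounded disorder]{Simplicity of eigenvalues in finite rank Anderson models with arbitrary bounded disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lattice Anderson model with a positive single-site potential on a finite box almost surely has only simple eigenvalues. The dimension, the box and the profile are arbitrary. So is the compactly supported distribution of the coupling constants, which may be Bernoulli. Matrix-valued potentials are covered as well, and no localization is assumed. This removes the geometric hypotheses and the absolute continuity assumption from theorems of Naboko, Nichols and Stolz.
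\end{abstract}

\maketitle

\section{Introduction}

\subsection{Models}

Simon \cite{Simon} proved that the discrete Anderson model with absolutely continuous disorder almost surely has no degenerate eigenvalue. This supports the expectation that persistent degeneracies need a symmetry, and that disorder leaves none. His proof uses two features of the model on which this expectation does not depend: each random variable multiplies an operator of rank one, and each can be varied continuously. Naboko, Nichols and Stolz \cite{NNS} studied two lattice models which lack the first feature. We treat these models without the second as well.

Let $h_0$ be the adjacency operator of $\Z^d$. Fix $L=(L_1,\dots,L_d)\in\N^d$, put $nL=(n_1L_1,\dots,n_dL_d)$, and divide $\Z^d$ into the \emph{tiles}
\[
C_n=C_0+nL,\qquad C_0=\prod_{j=1}^d\{0,\dots,L_j-1\}.
\]
Given $f:C_0\to(0,\infty)$ and a real symmetric $k\times k$ matrix $W$, define on $\ell^2(\Z^d;\C^k)$
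\begin{equation}\label{model}
H_\omega=h_0+V_\omega,\qquad V_\omega=\sum_{n\in\Z^d}\omega_nf_nW,\qquad f_n=f(\cdot-nL).
\end{equation}
The $\omega_n$ are independent real random variables with a common distribution $\mu$. The models of \cite{NNS} are two special cases.

\subsection*{Model A} The tiles are single sites, $f=1$, and $W$ is positive definite.

\subsection*{Model B} The tiles and $f$ are arbitrary, $k=1$ and $W=1$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Let $d$, $L$ and $f:C_0\to(0,\infty)$ be arbitrary, and let $\mu$ be any compactly supported probability measure. Suppose that the non-zero eigenvalues of $W$ are simple. Then, almost surely, every eigenvalue of $H_\omega$ is simple.
\end{theorem}

The condition on $W$ is empty for Model B. If it fails, $H_\omega$ contains two copies of one scalar random operator.

In \cite{NNS} the measure $\mu$ has a bounded, compactly supported density. Under this assumption simplicity is proved there for Model A with simple $W$, and for Model B in three cases: $f$ is injective, $f$ is constant on a segment, or $f$ is constant on a $2\times2$ square in $\Z^2$. Theorem~\ref{thm:main} contains these results. It does not address singular continuous spectrum, unbounded disorder or the continuum model.

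The proof starts from two orthonormal real eigenfunctions $u,v$ with the same eigenvalue. The vector $w=u+iv$ is isotropic, and it hardly changes when a distant block of the potential is resampled. This forces bilinear relations between the restrictions to the block of the resulting eigenfunctions. In Section~\ref{sec:criterion} we use these relations to reduce Theorem~\ref{thm:main} to two statements. The first, proved in Sections~\ref{sec:scatter} and~\ref{sec:isotropic}, says that such relations make $w$ much smaller at the center of a typical block than elsewhere in the block. The second, proved in Sections~\ref{sec:rays} and~\ref{sec:peaks}, says that no bounded solution behaves in this way on nearly all blocks.

\subsection{Context}

For rank one and absolutely continuous $\mu$, Klein and Molchanov \cite{KM} gave another proof of simplicity in the localized regime, and Jak\v si\'c and Last \cite{JL} proved that the whole singular spectrum is simple. For Model B with constant $f$ and absolutely continuous $\mu$, Mallick \cite{Mallick} bounded the multiplicity of the singular spectrum by $2^d-d$. He obtained simplicity under arithmetic conditions on the numbers $L_j+1$. Mallick and Dolai \cite{MD} gave a general bound in terms of Birman--Schwinger matrices. Dietlein and Elgart \cite{DE} proved simplicity at the bottom of the spectrum in the continuum, again for $\mu$ with a density.

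For rank one Bernoulli potentials on a large finite box, Ganguly and Nachmias \cite{GN} showed that with high probability the multiplicities are bounded and almost all eigenvalues are simple. They also report a machine-generated proof of a statement which implies simplicity of all eigenvalues in that setting. Their deduction of multiplicity bounds relies on rank one.

Several earlier ideas enter below. Verifying a non-degeneracy condition at large energy and then transferring it to the spectrum is the strategy of \cite{NNS}, although our transfer is algebraic. Section~\ref{sec:isotropic} is related to the corank reduction arguments for random symmetric matrices \cite{CTV}. Sections~\ref{sec:rays} and~\ref{sec:peaks} belong to the study of discrete unique continuation in \cite{DS,Li,LZ,LLZ,GN}. Exposing the potential along diagonals goes back to Ding and Smart \cite{DS}, and \cite{GN} combines it with a dimension count for the Cauchy data. For rank one, estimates close to Proposition~\ref{prop:large} are due to Li \cite{Li} for $d=2$ and, with logarithmic losses, to Li, Liu and Zhang \cite{LLZ} for all $d$. We need tiles, and we need a comparison of nearby values up to a bounded factor. Lemma~\ref{lem:track} combines the ellipsoid method with the device of indexing predictors by the times of their mistakes \cite{BPS}.

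\section{Simplicity through isotropic families}\label{sec:criterion}

If $\mu$ is a point mass, $H_\omega$ has no eigenvalues by Lemma~\ref{lem:noatoms}. The same holds for $h_0$. We may thus assume that $W=\operatorname{diag}(\lambda_1,\dots,\lambda_k)$ with distinct non-zero $\lambda_i$, and fix two points $a\ne b$ of $\supp\mu$ with $a\neq0$.

A \emph{configuration} on a union of tiles assigns a point of $\supp\mu$ to each of these tiles. Let $V_*$ be a common bound for all $V_\omega$. We write $\Lambda_r(x)=\{y\in\Z^d:|y-x|_\infty\le r\}$ and $\Lambda_r=\Lambda_r(0)$. The interior $B^\circ$ of a set $B$ consists of those of its sites whose neighbors all lie in $B$. Let $B_r$ be the union of the tiles $C_n$ with $|nL|\le r$, where $|\cdot|$ is the Euclidean norm. For vector-valued functions we put
\[
\|w\|_B=\sup_{x\in B}|w(x)|,\qquad w^Tw'=\sum_{x,i}w^{(i)}(x)\,w'^{(i)}(x).
\]
The pairing is bilinear, and ``symmetric'' refers to it. The letters $C,c$ without index denote positive constants which may change from line to line.

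Let $\Xi$ be a finite set of configurations on $B_R$. A family of functions $w_\eta:B_R\to\C^k$, $\eta\in\Xi$, is \emph{isotropic at $E\in\C$} if
\begin{equation}\label{isotropic}
(H_\eta-E)w_\eta=0\ \text{ on }B_R^\circ,\qquad w_\eta^T(V_{\eta'}-V_\eta)w_{\eta'}=0\qquad(\eta,\eta'\in\Xi).
\end{equation}
The first of our two statements plays the role of an absence of local symmetries.

\begin{theorem}\label{thm:iso}
There is $\rho>0$ such that for all $p,\eps>0$ there is $R$ with the following property. Let $\PP_*=\bigotimes_{C_n\subset B_R}\mu_n$, where each $\mu_n$ is a finitely supported probability measure on $\supp\mu$ which gives mass at least $p$ to both $(a-\rho,a+\rho)$ and $(b-\rho,b+\rho)$. Then, for all but finitely many $E\in\C$, every family indexed by $\Xi=\supp\PP_*$ and isotropic at $E$ satisfies
\[
\PP_*\big(w_\eta|_{C_0}\ne0\big)\le\eps .
\]
\end{theorem}

The second is a substitute for unique continuation. Call $x$ an \emph{$(r,K)$-peak} of $w$ if $0<\|w\|_{\Lambda_r(x)}\le e^K|w(x)|$.

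\begin{theorem}\label{thm:peaks}
There is a countable set $\mathcal E\subset\R$ such that for every $E_*\in\R\setminus\mathcal E$ there are an open interval $I\ni E_*$ and $c_*>0$ with the following property. For every $r$ there is $K$ such that, almost surely, all bounded solutions $w\ne0$ of $H_\omega w=Ew$ with $E\in I$ satisfy
\[
\liminf_{R\to\infty}|\Lambda_R|^{-1}\,\#\{x\in\Lambda_R: x\text{ is an $(r,K)$-peak of }w\}\ge c_*.
\]
\end{theorem}

It is essential that $c_*$ does not depend on $r$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set of $(\omega,E,u,v)$ such that $u,v$ are real orthonormal vectors in $\ker(H_\omega-E)$ is closed in a Polish space. By the Jankov--von Neumann theorem \cite{Kechris}, its projection to the first coordinate is measurable for the completion of $\PP$, and on this projection $(E,u,v)$ can be chosen as a measurable function of $\omega$. The projection is shift invariant. So if the theorem fails, $E$ and $w=u+iv$ are defined almost surely.

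Let $\omega,\omega'$ differ only on a finite set $B$, with corresponding $E,w$ and $E',w'$. Then
\[
w^T(V_{\omega'}-V_\omega)w'=(E'-E)\,w^Tw',
\]
and the same holds with $\bar w$ in place of $w$. Since $w^Tw=0$ and $\bar w^Tw=2$, these two identities give
\begin{equation}\label{almostiso}
|w^T(V_{\omega'}-V_\omega)w'|\le C|B|\,\|w-w'\|_{\ell^2}\,\|w\|_B\|w'\|_B\qquad\text{if }\|w-w'\|_{\ell^2}\le1.
\end{equation}

By Lemma~\ref{lem:noatoms}, $\PP(E\in\mathcal E)=0$. Hence one of the intervals in Theorem~\ref{thm:peaks} has $3\eps:=c_*\PP(E\in I)>0$. Let $2p$ be the smaller of the $\mu$-masses of the two intervals in Theorem~\ref{thm:iso}, and take $R$ from that theorem. Take $K$ from Theorem~\ref{thm:peaks} with $r=\operatorname{diam}B_R$. By Fatou's lemma there are sites $x_j\in C_{n_j}$ with $|x_j|\to\infty$ and
\begin{equation}\label{manypeaks}
\liminf_{j\to\infty}\PP(x_j\text{ is an $(r,K)$-peak of }w)\ge3\eps .
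\end{equation}

Independently of $\omega$, draw $m$ independent samples from $\mu$ for each tile of $B_R$. Let $\PP_*$ be the product of their empirical measures. For large $m$ it satisfies the hypothesis of Theorem~\ref{thm:iso} with probability at least $1-\eps$. Each choice $\iota$ of one sample index per tile gives a configuration on $B_R$. Let $\omega^{j,\iota}$ be obtained from $\omega$ by placing this configuration on $B_R+n_jL$. It has distribution $\PP$.

A measurable function of $\omega$ is a limit in probability of functions of finitely many coordinates. Therefore $(E,w)(\omega^{j,\iota})\to(E,w)(\omega)$ in $\R\times\ell^2$ in probability. After passing to a subsequence, this holds almost surely for every $\iota$.

Fix samples satisfying the hypothesis of Theorem~\ref{thm:iso}. By Lemma~\ref{lem:noatoms}, $E(\omega)$ almost surely avoids their finite set of exceptional energies. Restrict each $w(\omega^{j,\iota})$ to $B_R+n_jL$, translate it to $B_R$, and normalize it unless it vanishes. By \eqref{almostiso}, every subsequential limit of these families is isotropic at $E(\omega)$. If $x_j$ is a peak of $w(\omega^{j,\iota})$ along the subsequence, the corresponding limit does not vanish on $C_0$. So the fraction of those $\iota$ for which $x_j$ is a peak has upper limit at most $\eps$. Taking expectations, the probabilities in \eqref{manypeaks} have upper limit at most $2\eps$, a contradiction.
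\end{proof}

\section{Scattering off tiles at large energy}\label{sec:scatter}

In this section $E\ge E_0$, where $E_0$ is a large number depending only on the model. Put $A_\omega=E-H_\omega$, $G_\omega=A_\omega^{-1}$ and $\theta=2d/(E-V_*)\le1/(8d)$. We have the maximum principle
\begin{equation}\label{maxprinciple}
|w(x)|\le\theta\max_{|y-x|=1}|w(y)|\qquad\text{if }(A_\omega w)(x)=0.
\end{equation}
By the Neumann series, $G_\omega$ has norm at most $C/E$ on $\ell^2$ and on $\ell^\infty$, and
\begin{equation}\label{decay}
|G_\omega(x,y)|\le C\theta^{|x-y|_1}\le Ce^{-2|x-y|}.
\end{equation}
The same holds for $A=E-h_0-V$ and $G=A^{-1}$ with any real scalar potential $|V|\le V_*$. We write $x=(x_1,x')$.

Call a scalar function $q\ne0$ supported in a tile $C_n$ \emph{admissible} if
\[
\|q\|_{C_n\setminus C_n^\circ}\ge\frac{\min f}{\max f}\,\|q\|_{C_n}.
\]
By \eqref{maxprinciple}, $f_nw$ is admissible whenever $w|_{C_n}\ne0$ and $Aw=0$ on $C_n^\circ$.

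\begin{lemma}\label{lem:halfspace}
Let $d\ge2$ and let $q$ be admissible. Then $g=Gq$ does not vanish identically on any half-space.
\end{lemma}

\begin{proof}
Let $q$ be supported in $C_0$. Suppose that $e^{\zeta\cdot x}g(x)$ is bounded, where $e^{\zeta_1}\ge4(E+V_*)$ and $e^{\zeta_1}\ge8d\,e^{|\zeta_j|}$ for $j\ge2$. We claim that $g$ is supported in the cone
\[
\mathcal K=\{x:y_1-x_1\ge|y'-x'|_1\text{ for some }y\in C_0\}.
\]
For $x\notin\mathcal K$, the equation at $x+e_1$ expresses $g(x)$ through the values at $x+e_1$, $x+2e_1$ and $x+e_1\pm e_j$, $j\ge2$. These sites also lie outside $\mathcal K$. Thus the supremum of $e^{\zeta\cdot x}|g(x)|$ outside $\mathcal K$ is at most $\frac14+\frac1{16}+\frac14$ times itself, which proves the claim.

Now let $g=0$ on $\{\nu\cdot x>s\}$. After permuting and reflecting coordinates, $\nu_1=\max_j|\nu_j|$. By \eqref{decay} the claim applies to $\zeta=t\nu+\log(8d)e_1$ with $t$ large. On $\mathcal K$ we have $|x_1|\ge|x_2|-C$, so $|g(x)|\le C\theta^{2|x_2|}$ everywhere. As $\theta^{-2}\ge4(E+V_*)$, the claim now applies with $e_2$ and with $-e_2$ in place of $e_1$. Hence $g$ has finite support.

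The equation just beyond the extreme sites of this support, in each coordinate direction, shows that $\supp g\subset C_0^\circ$. Then $\|q\|_{C_0\setminus C_0^\circ}\le2d\|g\|_{C_0}$, while $\|q\|_{C_0}\ge(E-V_*-2d)\|g\|_{C_0}$. For large $E_0$ this contradicts admissibility.
\end{proof}

\begin{lemma}\label{lem:perron}
Fix $i\le k$ and let $V^{\rm per}=a\lambda_i\sum_nf_n$. For each unit vector $\nu$, the equation $(E-h_0-V^{\rm per})\psi=0$ has a positive solution
\[
\psi_\nu(x)=e^{\gamma_i(\nu)\,\nu\cdot x}\,\pi_\nu(x),
\]
where $\pi_\nu$ is periodic, $\gamma_i(\nu)=\gamma_i(-\nu)>0$, and both are real analytic in $\nu$. The numbers $\gamma_1(\nu),\dots,\gamma_k(\nu)$ are distinct. If $q$ is admissible, then $\psi_\nu^Tq\neq0$ for some $\nu$.
\end{lemma}

\begin{proof}
For $\zeta\in\R^d$, let $e^{-\zeta\cdot x}(h_0+V^{\rm per})e^{\zeta\cdot x}$ act on functions with periods $L_je_j$. Up to an additive constant, this is an irreducible non-negative matrix. Its Perron eigenvalue $\mathcal P(\zeta)$ and normalized positive eigenvector $\pi$ are real analytic, and $|\mathcal P(\zeta)-2\sum_j\cosh\zeta_j|\le V_*$. By transposition, $\mathcal P$ is even. It is convex, because the spectral radius of a matrix with log-convex entries is log-convex \cite{Kingman}. So $\mathcal P(\gamma\nu)=E$ has exactly one positive root $\gamma=\gamma_i(\nu)$, and this root is simple. The roots for different $i$ differ, because the potentials $a\lambda_if$ are strictly ordered and $\mathcal P$ is strictly increasing in the potential.

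Pairing the eigenvalue equation with $\pi$ gives
\[
\sum_j\cosh\zeta_j\,\|\pi(\cdot+e_j)-\pi\|_{\ell^2(C_0)}^2\le2V_*\|\pi\|_{\ell^2(C_0)}^2 .
\]
Thus $\max\pi\le2\min\pi$ when all $|\zeta_j|$ are large.

Suppose the last assertion fails for energies $E_m\to\infty$ and normalized admissible $q_m\to q$ on $C_0$. The limit $q$ is not identically zero on some face of $C_0$, say $x_1=L_1-1$. Fix $\zeta_2\gg\dots\gg\zeta_d\gg1$ so that one of the terms $|q(x)|e^{\zeta'\cdot x'}$ on this face exceeds three times the sum of the others. Choose $\zeta_1>0$ with $\mathcal P(\zeta)=E_m$. Then $\zeta_1\to\infty$, so a single term dominates $\sum_xe^{\zeta\cdot x}\pi(x)q_m(x)$. This sum is therefore non-zero for large $m$, a contradiction.
\end{proof}

The next result says that a bounded cluster of tiles can always destroy isotropy.

\begin{proposition}\label{prop:twist}
There are $\ell\in\N$ and $c_0>0$ with the following property. Let $E\in[E_0,E_0+1]$, $r\ge\ell$ and $x_0\in B_r$. Let $Z$ be the union of the tiles of $B_r$ which meet $\Lambda_\ell(x_0)$, and let $\omega$ be a configuration on $\Z^d$ equal to $a$ on $Z$. Suppose that $w:B_r\to\C^k$ satisfies
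\[
A_\omega w=0\text{ on }B_r^\circ,\qquad\|w\|_{B_r}\le2,\qquad|w(x_0)|\ge\tfrac12 .
\]
For a configuration $\eta$ on $Z$ put $U_\eta=(V_\eta-V_\omega)\chi_Z$ and
\[
\tau(\eta)=w^TU_\eta(1-G_\omega U_\eta)^{-1}w .
\]
Then $|\tau(\eta)|\ge4c_0$ for some $\eta$ with values in $\{a,b\}$.
\end{proposition}

\begin{proof}
Otherwise take counterexamples with $\ell\to\infty$ and $c_0\to0$. Translate each by a period so that $x_0\in C_0$, and pass to a pointwise convergent subsequence. The translates of $B_r$ converge to a union of tiles $D$. Since they are discretized Euclidean balls of diverging radius, $D$ contains a half-space $\{\nu\cdot x>s_0\}$, $|\nu|=1$. The limiting configuration $\omega$ equals $a$ on $D$. The limiting function $w$ is bounded and not identically zero on $D$, and $A_\omega w=0$ on $D^\circ$. Extend it by zero.

Identify $\eta$ with the set of tiles where it equals $b$. Then $\tau(\eta)=0$ for every finite set $\eta$ of tiles in $D$. Put $w_\eta=(1-G_\omega U_\eta)^{-1}w$ and $G_\eta=(A_\omega-U_\eta)^{-1}$, so that $(A_\omega-U_\eta)w_\eta=0$ on $D^\circ$. If $\eta'$ arises from $\eta$ by adding a tile $C_n\subset D$, the resolvent identity gives
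\begin{gather}
0=\tau(\eta')-\tau(\eta)=(b-a)\,w_\eta^Tf_nWw_{\eta'},\label{null}\\
w_{\eta'}-w_\eta=(b-a)\,G_\eta f_nWw_{\eta'}.\label{scatter}
\end{gather}
In particular $\|w_{\eta'}-w_\eta\|_{C_n}\le CE_0^{-1}\|w_\eta\|_{C_n}$, and this holds for each component separately.

Among the components of $w$ which are not identically zero, let $w^{(i)}$ have the smallest $\gamma=\gamma_i(\nu)$. The symbols $\psi_{\nu}$ and $V^{\rm per}$ will refer to this component.

\smallskip
\emph{Step 1. For each $\eta$ there are $C,\eps>0$ such that}
\begin{equation}\label{fast}
|w^{(i)}_\eta(x)|\le Ce^{-(\gamma+\eps)\nu\cdot x}\qquad(x\in\Z^d).
\end{equation}
On a half-space $\Pi=\{\nu\cdot x>s_1\}$, the function $w_\eta$ solves the periodic equation. For large $C$, the bounded function $(|w_\eta^{(i)}|-C\psi_{-\nu})^+$ vanishes outside $\Pi$ and satisfies the inequality in \eqref{maxprinciple} on $\Pi$. So it is zero, and $\varphi=w_\eta^{(i)}/\psi_{-\nu}$ is bounded. In the same way, all other components of $w_\eta$ are $O(e^{-\gamma'\nu\cdot x})$ for some $\gamma'>\gamma$.

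On $\Pi$, the value $\varphi(x)$ is an average of the neighboring values with positive periodic weights. Let $M(s)=\sup_{\nu\cdot x\ge s}|\varphi(x)|$. If \eqref{fast} fails, then for each $\eps>0$ there is an integer $s\ge1/\eps$ with
\[
M(s)\ge e^{-\eps s},\qquad M(s-j)\le e^{\eps j}M(s)\quad(j=0,\dots,s).
\]
Choose $x_\eps$ with $\nu\cdot x_\eps\ge s$ and $|\varphi(x_\eps)|\ge(1-\eps)M(s)$. As $\eps\to0$, every subsequential limit of $\varphi(x_\eps+\cdot)/\varphi(x_\eps)$ has the averaging property, has modulus at most $1$, and equals $1$ at the origin. Hence it is constant. Near $x_\eps$, the other components of $w_\eta$ are smaller than the $i$th by a factor $O(e^{-(\gamma'-\gamma-\eps)s})$.

So on the tile $C_n$ containing $x_\eps$, the function $w_\eta$ is asymptotically a multiple of a real function with only one non-zero component. It follows that
\[
|w_\eta^Tf_nWw_{\eta'}|\ge\big(|\lambda_i|\min f-CE_0^{-1}-o(1)\big)\|w_\eta\|_{C_n}^2>0,
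\]
where $C$ depends only on the model. This contradicts \eqref{null} and proves \eqref{fast}.

If $d=1$, the bounded solution $w^{(i)}$ is a non-zero multiple of $\psi_{-\nu}$ on the interval $D$. This already contradicts \eqref{fast}.

\smallskip
\emph{Step 2. The bounds \eqref{fast} are impossible for $d\ge2$.}
Apply \eqref{scatter} to $\eta=\emptyset$ and a tile where $w^{(i)}\ne0$. By Lemma~\ref{lem:halfspace}, there is $\eta$, consisting of at most this tile, such that $w_\eta^{(i)}$ is non-zero on tiles $C_n$ with $\nu\cdot nL$ arbitrarily large. Add such a tile to obtain $\eta'$, and translate it to $C_0$. Then $g=w^{(i)}_{\eta'}-w^{(i)}_\eta$ satisfies
\[
(E-h_0-V^{\rm per})g=q+\widetilde Vg,\qquad|g(x)|\le C\|q\|_{C_0}e^{-2|x|}.
\]
Here $q$ is admissible, $|\widetilde V|\le2V_*$, and $\widetilde V$ is supported in $\{\nu\cdot x\le-s\}$, with $s$ as large as we please.

Fix a connected open neighborhood $\mathcal U$ of $\nu$ in the sphere on which $|\gamma_i(\nu')\nu'-\gamma\nu|<1$. For $\nu'\in\mathcal U$ let
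\[
F(\nu')=\psi_{\nu'}^Tq+\psi_{\nu'}^T\widetilde Vg .
\]
The second term is a finite combination of Laplace transforms, evaluated inside their domains of convergence. Hence $F$ is real analytic. The same term is $o(\|q\|_{C_0})$ as $s\to\infty$, uniformly on $\mathcal U$.

A weighted geometric mean of \eqref{fast} and the decay bound for $g$ gives $|g(x)|\le C'e^{-\gamma\nu\cdot x-\eps'|x|}$ for some $C',\eps'>0$. For $\nu'$ close to $\nu$ we may therefore sum by parts, and find
\[
F(\nu')=\psi_{\nu'}^T(E-h_0-V^{\rm per})g=0.
\]
Thus $F=0$ on $\mathcal U$.

On the other hand, the sphere is connected, so by Lemma~\ref{lem:perron} the function $\psi_{\nu'}^Tq$ does not vanish identically on $\mathcal U$. The normalized admissible $q$ form a compact set, so $\sup_{\mathcal U}|\psi_{\nu'}^Tq|\ge c\|q\|_{C_0}$. For large $s$ this is a contradiction.
\end{proof}

The function $\tau$ is Lipschitz, uniformly in the data of the proposition, and it vanishes at $\eta\equiv a$. Choose $\rho$ so that changing every coordinate of $\eta$ by less than $\rho$ changes $\tau$ by at most $c_0$. If the coordinates of $\eta$ are independent with distributions as in Theorem~\ref{thm:iso}, then
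\begin{equation}\label{anti}
\inf_{z\in\C}\PP_*\big(|\tau(\eta)-z|\ge c_0\big)\ge p_0:=p^{(2\ell+1)^d}.
\end{equation}

\section{Vanishing of isotropic families}\label{sec:isotropic}

We prove Theorem~\ref{thm:iso}, first for $E\in[E_0,E_0+1]$. Fix an isotropic family, let $R$ be large and put $s=\lceil\log^2R\rceil$. We reveal the configuration from the outside inwards, in layers of thickness $2s$.

Let $r\le R$ and fix the configuration on $B_R\setminus B_r$. Extend it by the value $a$ to a configuration $\omega$ on $\Z^d$, and write $A=A_\omega$, $G=G_\omega$. A \emph{Green matrix} at radius $r$ is a symmetric operator $\Gamma$ on $\ell^2(B_r;\C^k)$ such that
\[
\|\Gamma-\chi_{B_r}G\chi_{B_r}\|\le e^{-s},\qquad A\Gamma q=q\ \text{ on $B_r^\circ$ for all }q .
\]
For those $\eta\in\Xi$ which agree with $\omega$ on $B_R\setminus B_r$, define on $B_r$
\[
q_\eta=(V_\eta-V_\omega)w_\eta,\qquad u_\eta=w_\eta-\Gamma q_\eta .
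\]
Let $\mathcal N$ be the span of the $u_\eta$, and call $j=\dim\mathcal N$ the \emph{defect} of $\Gamma$. Every $u\in\mathcal N$ satisfies $Au=0$ on $B_r^\circ$. If $j=0$, then $w_\eta=\Gamma(V_\eta-V_\omega)w_\eta$. Since $\|\Gamma\|$ is small, this forces $w_\eta=0$ on $B_r$.

\begin{lemma}\label{lem:defect}
Let $r'=r-2s\ge R/2$ and let $\Gamma$ have defect $j$. For each configuration on $B_r\setminus B_{r'}$ one can choose a Green matrix at radius $r'$ so that its defect $j'$ satisfies $\EE_*j'\le(1-cs^{-d})j$. Here $c>0$ depends only on $p$ and the model.
\end{lemma}

\begin{proof}
By \eqref{isotropic} and the symmetry of $\Gamma$, we have $u_\eta^Tq_{\eta'}=u_{\eta'}^Tq_\eta$. Hence there is a symmetric bilinear form $\sigma$ on $\mathcal N$ with
\begin{equation}\label{sigma}
\sigma(u,u_\eta)=u^Tq_\eta\qquad(u\in\mathcal N).
\end{equation}
Let $U$ be the part of $V_\eta-V_\omega$ in the layer $B_r\setminus B_{r'}$, and let $q'_\eta=\chi_{B_{r'}}q_\eta$. Put
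\[
\tilde u=(1-\Gamma U)^{-1}u,\qquad\Gamma_U=(1-\Gamma U)^{-1}\Gamma,\qquad T_U=U(1-\Gamma U)^{-1}.
\]
Then $w_\eta=\tilde u_\eta+\Gamma_Uq_\eta'$ and $q_\eta=T_Uu_\eta+(1-U\Gamma)^{-1}q'_\eta$. With $\sigma_U(u,u')=\sigma(u,u')-u^TT_Uu'$, equation \eqref{sigma} becomes
\[
\sigma_U(u,u_\eta)=\tilde u^Tq'_\eta .
\]
By Takagi's factorization, $\mathcal N$ has an orthonormal basis $(y_i)$ in which $\sigma_U$ is diagonal, with its singular values $s_i\ge0$ as entries. If $s_i>0$, the coefficient of $y_i$ in $u_\eta$ is $s_i^{-1}\tilde y_i^Tq'_\eta$. Thus, with $\delta=R^{-5d}$,
\[
w_\eta-\widetilde\Gamma q'_\eta\in\operatorname{span}\{\tilde y_i:s_i<\delta\},\qquad\text{where }\widetilde\Gamma=\Gamma_U+\sum_{s_i\ge\delta}s_i^{-1}\tilde y_i\tilde y_i^T .
\]
The operator $\widetilde\Gamma$ is symmetric and has norm at most $C/\delta$. It satisfies $(A-U)\widetilde\Gamma q=q$ on $B_r^\circ$, because $(A-U)\tilde u=0$ there for $u\in\mathcal N$. By \eqref{maxprinciple}, the columns of $\widetilde\Gamma-(A-U)^{-1}$ are $O(\delta^{-1}\theta^{2s})$ on $B_{r'}$. So the compression of $\widetilde\Gamma$ to $B_{r'}$ is a Green matrix, and
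\[
j'\le j-\#\{i:s_i\ge\delta\}.
\]
It remains to show that the last count has expectation at least $cs^{-d}j$.

Let $\mathcal N_0$ be spanned by the Takagi vectors of $\sigma$ whose singular values are at most $1+\sup_U\|T_U\|$. If $\dim\mathcal N_0\le j/2$, then $\sigma_U$ has at least $j/2$ singular values $\ge1$, and we are done. Otherwise, counting dimensions, we successively find $u_1,\dots,u_m\in\mathcal N_0$ and sites $x_1,\dots,x_m$, with $m\ge j/(2k(2s+1)^d)$, such that
\[
\|u_i\|_{B_r}=|u_i(x_i)|=1,\qquad u_i=0\ \text{ on }\Lambda_s(x_l)\cap B_r\text{ for }l<i .
\]
The $x_i$ are more than $s$ apart, and by \eqref{maxprinciple} they lie in $B_r\setminus B_r^\circ$. So the sets $Z_i$ attached to them by Proposition~\ref{prop:twist} are disjoint and lie in the layer.

Write $U=U_0+\sum_{l=1}^mU_l$ with $U_l=\chi_{Z_l}U$, and condition on $U_0$. Put
\[
G_0=(A-U_0)^{-1},\qquad w_i=u_i+G_0U_0u_i,\qquad T_l=U_l(1-G_0U_l)^{-1}.
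\]
We have $(A-U_0)w_l=0$ on $B_r^\circ$ and $|w_l-u_l|\le\frac12$. Therefore $\tau_l=w_l^TT_lw_l$ satisfies \eqref{anti}.

Consider the matrix $M_{ii'}=\sigma_U(u_i,u_{i'})$. Replacing $\Gamma$ by $G$ in $T_U$ causes an error $O(R^{-\infty})$. The resolvent identity gives
\[
u_i^TU(1-GU)^{-1}u_{i'}=u_i^TU_0w_{i'}+w_i^T(U-U_0)\big(1-G_0(U-U_0)\big)^{-1}w_{i'}.
\]
By \eqref{decay}, the blocks of $G_0$ between different $Z_l$ are $O(R^{-\infty})$, and so is $w_i$ on $Z_l$ for $l<i$. Hence $M=\widetilde M+O(R^{-\infty})$, where
\[
\widetilde M_{ii'}=M^0_{ii'}-\sum_{l\ge\max(i,i')}w_i^TT_lw_{i'}
\]
and $M^0$ does not depend on $U_1,\dots,U_m$.

Reveal $U_m,U_{m-1},\dots,U_1$ in this order and build an index set $J$, starting from $\emptyset$. At step $l$, the ratio of principal minors $\det\widetilde M_{J\cup\{l\}}/\det\widetilde M_J$ equals $z-\tau_l$, where $z$ is already known. Add $l$ to $J$ if this ratio has modulus at least $c_0$. At the end $|\det\widetilde M_J|\ge c_0^{|J|}$, and $\EE_*|J|\ge p_0m$ by \eqref{anti}.

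Since $\sum_i\|u_i\|_{\ell^2}^2\le CR^{2d}$ and $\sigma_U$ is bounded on $\mathcal N_0$, we have $\|\widetilde M\|\le CR^{2d}$. The determinant bound then shows that at least $|J|/2$ singular values of $\widetilde M$, and so of $M$, are at least $cR^{-2d}$. Hence at least $|J|/2$ singular values of $\sigma_U$ are at least $cR^{-4d}\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $E\in[E_0,E_0+1]$. Start at $r=R$ with $\Gamma=\chi_{B_R}G\chi_{B_R}$ and apply Lemma~\ref{lem:defect} $\lfloor R/4s\rfloor$ times. By Markov's inequality,
\[
\PP_*(w_\eta|_{C_0}\ne0)\le k|B_R|\,(1-cs^{-d})^{\lfloor R/4s\rfloor}.
\]
This is at most $\eps$ once $R$ is large in terms of $p$ and $\eps$.

Now fix $\PP_*$. Consider the pairs $(E,(w_\eta))$, with $E\in\C$, which satisfy \eqref{isotropic} and violate the conclusion. They form a constructible set, that is, a finite Boolean combination of zero sets of polynomials. By Chevalley's theorem its projection to the $E$-axis is constructible, hence finite or cofinite. The projection misses $[E_0,E_0+1]$, so it is finite.
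\end{proof}

\section{Propagation along diagonals}\label{sec:rays}

For $d=1$, Theorem~\ref{thm:peaks} follows from the boundedness of transfer matrices: for suitable $K$, one of any two neighboring sites is a peak. From now on $d\ge2$.

We regard $x_1$ as time and write the equation as
\begin{equation}\label{evolve}
w(x+e_1)=(\mathbf E-V_\omega(x))w(x)-w(x-e_1)-\sum_{j\ge2,\,\pm}w(x\pm e_j).
\end{equation}
For later use, $\mathbf E$ may be an $m\times m$ matrix, in which case $w$ takes values in $\C^k\otimes\C^m$. No constant in this section depends on $m$. Cauchy data $\phi$ on two planes $x_1\in\{s,s+1\}$ determine a solution $w_\phi$ on $\{x_1\ge s\}$. Write $y\prec x$ if $x_1-y_1>|x'-y'|_1$. The value $w_\phi(x)$ depends on $V_\omega(y)$ only if $y\prec x$.

For $q$ supported in $C_0$, let $G^+_\omega q$ be the solution $g$ of $(H_\omega-\mathbf E)g=q$ which vanishes for $x_1\le0$. It is supported in
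\[
\mathcal K^+=\{x:y\prec x\text{ for some }y\in C_0\}.
\]
We follow it along the directions $v=e_1\pm e_j$, $j\ge2$. The notation is given for $v=e_1+e_2$, and the other cases are analogous. Let $u(x)=x_1-x_2$, $\bar u(x)=x_1+x_2$ and $\bar u_0=\max_{C_0}\bar u$. Note that
\begin{equation}\label{order}
y\prec x\quad\Longleftrightarrow\quad\min\{u(x-y),\bar u(x-y)\}>\sum_{j\ge3}|x_j-y_j| .
\end{equation}
For a constant $D$ and integers $t\ge0$ put
\[
Y_v(t)=\{x\in\mathcal K^+:\ u(x)\le D,\ \bar u(x)-\bar u_0\in\{t,t+1\}\}.
\]
This set lies within bounded distance of $tv/2$.

At $x\notin C_0$, the equation expresses $g(x+e_1)+g(x-e_2)$ through values of $g$ with smaller $u$. Use it on the plane $\bar u=\bar u_0+t+1$, by induction on $u$, which is bounded below on $\mathcal K^+$. We see that the restrictions of $g$ to $Y_v(t)$ and $Y_v(t+1)$ determine each other through uniformly bounded linear maps. In particular,
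\begin{equation}\label{alongray}
\|g\|_{Y_v(t)}\ge e^{-Ct}\|g\|_{Y_v(0)} .
\end{equation}
For $\omega,\omega'$ which agree outside $C_0$, define a linear map on functions on $C_0$ by
\[
\mathcal R_v(\mathbf E)w=\Big(\big(G^+_\omega(V_{\omega'}-V_\omega)w\big)\big|_{Y_v(0)},\ \big((H_{\omega'}-\mathbf E)w\big)\big|_{C_0^\circ}\Big).
\]
It is a polynomial in $\mathbf E$ of bounded degree and involves boundedly many $\omega_n$.

\begin{lemma}\label{lem:injective}
One can choose $D$ so that $\mathcal R_v(E_0)$ is injective whenever $\omega_0\ne\omega_0'$.
\end{lemma}

\begin{proof}
We may treat one component at a time. If $w\neq0$ and the second entry of $\mathcal R_v(E_0)w$ vanishes, then $q=fw$ is admissible. So it suffices to find $D$ such that $g=G_\omega^+q$ is non-zero on $Y_v(0)$ for all $\omega$ and all normalized admissible $q$. By compactness, it is enough to find $D$ for each pair $(\omega,q)$.

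If no $D$ works, the recursion above gives $g=0$ on $\{\bar u\ge\bar u_0\}$. Then $g$ is supported on finitely many planes $\bar u=\text{const}$. Outside $C_0$, the equation expresses $g(x+e_1)+g(x+e_2)$ through nearby values with smaller $\bar u$. Summing along lines of direction $e_1-e_2$, one plane after another, shows that $g$ is polynomially bounded. By iterating \eqref{maxprinciple}, a polynomially bounded solution of the homogeneous equation on $\Z^d$ at energy $E_0$ is zero. So $g=-G_\omega q$, contrary to Lemma~\ref{lem:halfspace}.
\end{proof}

Fix this $D$, and let $\omega_0'$ be an independent copy of $\omega_0$. If $\omega_0\ne\omega_0'$, the number of $E$ for which some $\mathcal R_v(E)$ fails to be injective is bounded by a constant. So only countably many $E$ satisfy
\[
\PP(\omega_0\neq\omega_0'\text{ and some $\mathcal R_v(E)$ is not injective})>0.
\]
Let $\mathcal E$ consist of these energies, together with the corresponding ones for the reversed direction of time. Fix $E_*\notin\mathcal E$, and put $4p_1=\PP(\omega_0\ne\omega_0')>0$.

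Given $\delta>0$, call $C_0$ \emph{regular} if the pairs $(\omega_0,\omega_0')$ for which all $\mathcal R_v(E_*)$ have least singular value at least $\delta$ form a set of $\mu\otimes\mu$-measure at least $2p_1$. Regularity of $C_n$ is defined by translation. It depends on the variables within a fixed distance of $C_n$, but not on $\omega_n$. The probability $\eps_0$ that a tile is not regular tends to $0$ with $\delta$. We fix $\delta$ small enough for Lemmas~\ref{lem:cone} and~\ref{lem:animals}.

Expanding in powers of $\mathbf E-E_*$, we find $\rho_1\in(0,\frac12)$ such that these lower bounds persist, with $\delta/2$ in place of $\delta$, for all matrices with $\|\mathbf E-E_*\|\le2\rho_1$. Only such $\mathbf E$ will be used. Let
\[
I=(E_*-\rho_1,E_*+\rho_1),\qquad e^\beta=|E_*|+1+V_*+2d .
\]
By \eqref{evolve}, solutions grow by at most the factor $e^\beta$ per time step. Also, from any site $x$ one can move to one of $x+e_1$, $x+2e_1$, $x+e_1\pm e_j$ ($j\ge2$) while $|w|$ decreases by at most this factor. A sequence of such steps will be called a \emph{chain}.

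In the next two lemmas $\mathcal C$ is a compact set of Cauchy data supported in a fixed finite set, and all sets considered lie later than the initial planes. Put
\[
[Y]=\max_{\phi\in\mathcal C}\|w_\phi\|_Y,\qquad[C_n]^*=\max_{\omega_n\in\supp\mu}[C_n].
\]

\begin{lemma}\label{lem:ray}
Fix all variables except $\omega_n$, and suppose that $C_n$ is regular. Then, for all $v$ and $t\ge0$,
\[
\PP\big([nL+Y_v(t)]\ge e^{-C(1+t)}[C_n]^*\big)\ge p_1 .
\]
\end{lemma}

\begin{proof}
Let $n=0$. Choose $\phi$ which attains $[C_0]^*$ for some value of $\omega_0$. The solutions $w,w'$ with data $\phi$ for two values $\omega_0,\omega_0'$ satisfy $w-w'=G^+_\omega(V_{\omega'}-V_\omega)w'$. First, this gives $\|w\|_{C_0}\le C\|w'\|_{C_0}$, so $\|w'\|_{C_0}\ge c[C_0]^*$ for every $\omega_0'$. Second, regularity and \eqref{alongray} give
\[
\|w-w'\|_{Y_v(t)}\ge c\delta e^{-Ct}\|w'\|_{C_0}
\]
for a set of pairs of measure at least $2p_1$. For each such pair, one of $w,w'$ has at least half this size on $Y_v(t)$.
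\end{proof}

By composing diagonals we can reach a whole cone. Let
\[
\Delta(y,t)=\{x:|x'-y'|_1\le y_1-x_1\le t\},\qquad\mathcal W(y,t)=\{x\in\Lambda_{3t}(y):x_1>y_1-t\}.
\]

\begin{lemma}\label{lem:cone}
If $\delta$ is small, there are $p_2>0$ and $t_0\ge r_0\ge1$ such that the following holds for $t\ge t_0$. Conditionally on the variables of all tiles not contained in $\mathcal W(y,t)$,
\[
\PP\big([\Lambda_{r_0}(y)]\ge e^{-Ct}[\Delta(y,t)]\big)\ge p_2 .
\]
\end{lemma}

\begin{proof}
The values on the two earliest planes of $\Delta(y,t)$ are fixed by the conditioning, and they determine the solution in $\Delta(y,t)$. So there is a non-random site $x^*$ in these two planes of the cone with $[\Delta(y,t)]\le e^{\beta t}[\{x^*\}]$. For a constant $\kappa_1\in\N$ let
\[
Z_0=\{x\in\Lambda_{2\kappa_1}(x^*):x_1\ge x_1^*+\kappa_1\}.
\]
Following a chain, we get $[Z_0]\ge e^{-\beta\kappa_1}[\{x^*\}]$.

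Enumerate the directions as $v_1,\dots,v_{2d-2}$, and write $y-x^*=\sum_it_iv_i+O(1)$ with integers $0\le t_i\le t$. Let $Z_i$ be the union of the sets $nL+Y_{v_i}(2t_i)$ over the tiles $C_n$ which meet $Z_{i-1}$. Each $Z_i$ meets at most $\kappa_2$ tiles, and $Z_{2d-2}\subset\Lambda_{r_0}(y)$. None of these tiles is earlier than the earliest tile meeting $Z_0$. So if $\kappa_1$ and then $t_0$ are large, they lie in $\mathcal W(y,t)$, together with the tiles which determine their regularity. The constants $\kappa_1,\kappa_2,r_0$ do not depend on $t$ or $\delta$.

Suppose $\PP([Z_{i-1}]\ge h)\ge\pi$. Then for some tile $C_n$ meeting $Z_{i-1}$, the event that $C_n$ is regular and $[C_n]^*\ge h$ has probability at least $\pi/\kappa_2-\eps_0$. This event does not depend on $\omega_n$. Hence Lemma~\ref{lem:ray} gives
\[
\PP([Z_i]\ge e^{-Ct}h)\ge p_1(\pi/\kappa_2-\eps_0).
\]
Start with $\pi=1$ and iterate $2d-2$ times. The resulting bound is positive if $\eps_0$ is small.
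\end{proof}

\section{Positive density of peaks}\label{sec:peaks}

The lemmas of the last section concern Cauchy data chosen before the potential is revealed. We pass to all solutions at once by means of Lemma~\ref{lem:track}. It provides a small set of \emph{codes}, each of which defines an adapted sequence of ellipsoids of Cauchy data. For any given data, one of these sequences reproduces the size of the solution and changes only a few times.

Throughout, $w$ is a solution of $H_\omega w=Ew$ with $E\in I$ and $0<\sup|w|\le1$. Put
\[
S(R)=\{x\in\Lambda_R:|w(x)|\ge e^{-\beta R}\},\qquad n(R)=|S(R)|.
\]

\begin{proposition}\label{prop:large}
There is $c_1>0$ such that, almost surely, every such $w$ satisfies $n(R)\ge c_1R^d$ for all $R\ge R_0(w)$.
\end{proposition}

\begin{proof}
We find $M\in\N$ and $\alpha>0$ such that, almost surely for all large $R$, no solution satisfies
\begin{equation}\label{sparse}
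0<\bar n:=n(MR)\le\min\{\alpha R^d,\ M^{2d}n(R)\}.
\end{equation}
This suffices. Indeed, $\xi(R)=n(R)/R^d$ is positive for large $R$ and then satisfies
\[
\xi(MR)\ge\min\{\alpha M^{-d},M^d\xi(R)\}.
\]
So $\xi(M^i)\ge\alpha M^{-d}$ for large $i$, and $n(R)$ is non-decreasing.

Assume \eqref{sparse}. We shall choose first $M\ge21$, then a matrix size $m\ge4$, and then $\alpha$. Constants do not depend on these unless indicated.

\smallskip
\emph{Step 1. Many diagonals meet the set where $w$ is large.}
From each site of $S(R)$ follow a chain of $R$ steps. These chains lie in $S(3R)$, so $\bar n>R$. By Lemma~\ref{lem:animals}, at least half of the sites of each chain, and of each connected component of their union, lie in regular tiles. Let $\mathcal T$ be the set of points $nL$ such that $C_n$ is regular and meets $S(3R)$. Then $|\mathcal T|\ge c\,n(R)$.

By the Loomis--Whitney inequality \cite{LW}, among any $d$ linearly independent directions there is one in which at least $|\mathcal T|^{1-1/d}$ lines meet $\mathcal T$. Moreover, along a chain $u$ and $\bar u$ are non-decreasing and their sum increases. So at least $cR$ lines in one of the directions $e_1\pm e_2$ meet $\mathcal T$.

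Fix a large multiple $P$ of all $L_j$, depending only on $d$, $L$ and $D$. By pigeonholing, there are a direction $v$ and a residue class modulo $P\Z^d$ such that at least
\[
g:=c_2\max\{(M^{-2d}\bar n)^{1-1/d},\,R\}
\]
lines of direction $v$ contain a point of $\mathcal T$ in this class. Say $v=e_1+e_2$. Call $C_n$ a \emph{candidate} if it meets $\Lambda_{3R}$ and $nL$ lies in this class.

\smallskip
\emph{Step 2. Few parameters describe $w$.}
Let $N=\lfloor2\bar n/R\rfloor$. There are integers $s\in[-5R,-4R)$ and $s'\in[8R,9R)$ such that each of the sets $\{x_1\in\{s,s+1\}\}$ and $\{\bar u\in\{s',s'+1\}\}$ contains at most $N$ points of $S(MR)$. Let $F\subset\Lambda_{MR}$ consist of $N$ sites of the first set, including all its points of $S(MR)$.

From a fixed net of at most $Ce^{MR/m}$ points of $I$, choose $E'$ such that $\vartheta=(E-E')/\rho_1$ satisfies $|\vartheta|\le e^{-MR/m}$. Put
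\[
\mathbf w=(w,\vartheta w,\dots,\vartheta^{m-1}w),\qquad\mathbf E=E'+\rho_1\mathbf S,
\]
where $\mathbf S(z_1,\dots,z_m)=(z_2,\dots,z_m,0)$. Then $(H_\omega-\mathbf E)\mathbf w=(0,\dots,0,\rho_1\vartheta^mw)$. Thus the matrix energy gives an error $e^{-MR}$ from a much coarser net. Let $\phi=\chi_F\mathbf w\in\C^{kmN}$, so that $|\phi|^2\le kmN$. The solution $w_\phi$ at energy $\mathbf E$ satisfies
\begin{equation}\label{approx}
|w_\phi-\mathbf w|\le e^{(C-M)R}\qquad\text{on }\Lambda_{8R}\cap\{x_1\ge s\}.
\end{equation}

\smallskip
\emph{Step 3. An estimate for fixed parameters.}
Fix $\bar n$, $v$, the residue class, $s$, $s'$, $F$ and $E'$, with no reference to $w$. Number the $O(R^{d-1})$ lines of direction $v$ through the points $nL$ of the candidates in order of non-decreasing $u$. Let $Y_j$ be the union of the sets
\[
nL+Y_v(s'-\bar u_0-\bar u(nL))
\]
over the candidates on the $j$th line. For large $P$, these are disjoint sets of bounded size in $\Lambda_{8R}\cap\{\bar u\in\{s',s'+1\}\}$.

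Let $\mathcal F_j$ be generated by the variables of the non-candidates and of the candidates on the first $j$ lines. For large $P$, regularity of candidates is $\mathcal F_0$-measurable. By \eqref{order}, the solution with given data is $\mathcal F_j$-measurable on $Y_j$ and on the candidates of line $j$.

Apply Lemma~\ref{lem:track}, with $K=R$ and $T=\kappa_3R$, to the linear forms on $\C^{kmN}$ which give the components of the solution on $Y_1,Y_2,\dots$, in this order. Fix a code. At line $j$, compute $[\,\cdot\,]$ with the ellipsoid $\mathcal C=\{Q\le1\}$ reached just before $Y_j$, which is $\mathcal F_{j-1}$-measurable. Define indicator variables by
\begin{align*}
a_j=1&\iff[C_n]^*\ge e^{-4\beta R}\text{ for some regular candidate $C_n$ on line }j,\\
o_j=1&\iff[Y_j]\ge e^{-\kappa_4R}.
\end{align*}
The event that $C_n$ is the earliest candidate on line $j$ witnessing $a_j=1$ does not depend on $\omega_n$. So for a suitable $\kappa_4$, Lemma~\ref{lem:ray} gives $\EE(o_j|\mathcal F_{j-1})\ge p_1\EE(a_j|\mathcal F_{j-1})$. By Lemma~\ref{lem:mart},
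\begin{equation}\label{unlikely}
\PP\Big(\frac{p_1}3\sum_ja_j-\sum_jo_j\ge\frac{p_1g}4\Big)\le e^{-p_1g/4}.
\end{equation}

\smallskip
\emph{Step 4. The union bound.}
Take $\kappa_3\ge\kappa_4+3+14\beta$, so that $e^T$ bounds the norms of the forms. Take $M\ge\kappa_3$ so large that the error in \eqref{approx} is at most $e^{-T}$. Use the code which Lemma~\ref{lem:track} assigns to the data $\phi$ of Step~2. Since $Q(\phi)$ is at most polynomial in $R$, Step~1 gives $\sum_ja_j\ge g$.

If $o_j=1$ and no move occurs on $Y_j$, then \eqref{tracking} gives $\|w_\phi\|_{Y_j}\ge e^{-(\kappa_4+2)R}$. By \eqref{approx}, $Y_j$ then meets $S(MR)$. This happens for at most $N$ lines, and there are at most $10km\kappa_3N$ moves. Thus $\sum_jo_j\le CmN$.

For given $\bar n$, both $CmN$ and the logarithm of the number of choices of parameters and code are at most
\[
MR/m+C(M,m)\,N\log(2+R^{d-1}/N)+C\log R .
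\]
With $\xi=\bar n/R^d\le\alpha$, the middle term is at most $C'(M,m)\,\xi^{1/d}\log(1/\xi)\,\bar n^{1-1/d}$. Choose $m$ large and then $\alpha$ small, so that the whole expression is at most $p_1g/12$ for large $R$.

Then \eqref{sparse} implies one of the events in \eqref{unlikely}. Summing also over $\bar n\le R^d$, their total probability is at most $R^de^{-p_1c_2R/6}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

We next compare nearby values up to a bounded factor. Given $R$, call $y$ a \emph{forward $(t,K)$-record} if
\begin{equation}\label{record}
\|w\|_{\Delta(y,t)}\le e^K\max\{\|w\|_{\Lambda_{r_0}(y)},\,e^{-2\beta R}\}.
\end{equation}
\emph{Backward records} are defined with the opposite cone $2y-\Delta(y,t)$. The results of Section~\ref{sec:rays} also hold with time reversed. We adjust $I$ and the constants so that they serve both directions. An \emph{$r$-cube} is a translate of $\{0,\dots,r-1\}^d$ by an element of $r\Z^d$.

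\begin{proposition}\label{prop:records}
Let $\eps>0$ and $t\ge t_0$, and let $r$ and $K$ be large in terms of $\eps$ and $t$. Then, almost surely for all large $R$, the following holds for all $w$. Every union $U\subset\Lambda_{2R}$ of $r$-cubes contains at least $\frac13p_2|U|-\eps R^d$ forward $(t,K)$-records, and at least that many backward ones.
\end{proposition}

\begin{proof}
We treat forward records. Let $\phi$ be the restriction of $w$ to the two planes $x_1\in\{-3R,-3R+1\}$ inside $\Lambda_{9R}$. It lies in a space of dimension $O(R^{d-1})$. From a fixed net of $e^{CR}$ points of $I$, choose a scalar energy at which $\|w_\phi-w\|_{\Lambda_{3R}}\le e^{-2\beta R}$.

Fix this energy, the set $U$ and a residue class modulo $10t\Z^d$. List the points $y_j\in\Lambda_{2R}$ of this class in order of non-decreasing time. The windows $\mathcal W(y_j,t)$ are disjoint. Let $\mathcal F_j$ be generated by all variables except those of the tiles contained in the windows after the $j$th. The solution with given data is $\mathcal F_j$-measurable on $\Lambda_t(y_j)$.

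Apply Lemma~\ref{lem:track} to the components of the solution on $\Lambda_t(y_1),\Lambda_t(y_2),\dots$, with $T=CR\ge2\beta R$ and a constant $K_0$ in place of $K$. There are at most $CR^d/K_0$ moves and at most $\exp(CR^dK_0^{-1}\log K_0)$ codes.

For a fixed code, let $a_j$ be the indicator of $y_j\in U$. Let $o_j$ be $a_j$ times the indicator of the event in Lemma~\ref{lem:cone} at $y_j$, computed with the ellipsoid reached just before $\Lambda_t(y_j)$. Put $\eps'=\eps(10t)^{-d}/3$. By Lemmas~\ref{lem:cone} and~\ref{lem:mart},
\begin{equation}\label{successes}
\sum_jo_j\ge\frac{p_2}3\sum_ja_j-2\eps'R^d
\end{equation}
except with probability $e^{-2\eps'R^d}$.

There are at most $\exp(CR^d/r^d)$ sets $U$. Take $K_0$ and $r$ large. Since $d\ge2$, the total number of choices is then at most $e^{\eps'R^d}$ for large $R$, and the number of moves is at most $\eps'R^d$. By Borel--Cantelli, \eqref{successes} almost surely holds for all choices once $R$ is large.

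Now take the code assigned to $\phi$. If $o_j=1$ and no move occurs on $\Lambda_t(y_j)$, then \eqref{tracking} gives
\[
\|w_\phi\|_{\Delta(y_j,t)}\le k\,e^{2K_0+Ct}\max\{\|w_\phi\|_{\Lambda_{r_0}(y_j)},e^{-T}\}.
\]
This implies \eqref{record} for $K\ge2K_0+Ct+C$. Sum over the $(10t)^d$ residue classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peaks}]
Let the radius $r$ be given. Fix a small $\eps>0$, depending only on $c_1$ and $p_2$, and let $q=\lceil2\cdot5^d/\eps\rceil$. Starting from $t_0$, choose $r_i\ge t_i+r+r_0$ large enough for Proposition~\ref{prop:records} with $\eps$ and $t_i$, and put $t_{i+1}=30dr_i$, for $0\le i<q$. Choose one $K$ which works for all these $i$.

Fix $w$ and a large $R$. The sets of forward and of backward $(t_i,K)$-records in $\Lambda_{2R}$ decrease with $i$. So for some $i<q$ they lose at most $\eps R^d$ points in passing from $t_i$ to $t_{i+1}$. From now on, a record means a $(t_{i+1},K)$-record. Every union $U\subset\Lambda_{2R}$ of $r_i$-cubes contains at least $\frac13p_2|U|-2\eps R^d$ records of each kind. In particular, the $r_i$-cubes in $\Lambda_{2R}$ without a forward record have total volume at most $6\eps R^d/p_2$.

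Let $U$ be the union of the $r_i$-cubes $\mathcal Q$ which meet $S(R)$ and for which $\mathcal Q+10dr_ie_1$ contains a forward record. By Proposition~\ref{prop:large}, $|U|\ge(c_1-6\eps/p_2)R^d$. If $\eps$ is small, $U$ thus contains at least $\frac16p_2c_1R^d$ backward records.

Let $y\in\mathcal Q$ be one of them, and let $y^+$ be a forward record in $\mathcal Q+10dr_ie_1$. Then $\Lambda_{r_i}(y)\subset\Delta(y^+,t_{i+1})$, and $\Lambda_{r_0}(y^+)$ lies in the opposite cone at $y$. The two record inequalities give
\[
e^{-\beta R}\le\|w\|_{\Lambda_{r_i}(y)}\le e^{2K}\max\{\|w\|_{\Lambda_{r_0}(y)},e^{-2\beta R}\}.
\]
For large $R$ the first entry of the maximum is the larger one. So a point of $\Lambda_{r_0}(y)$ where $|w|$ is maximal is an $(r,2K)$-peak. Each peak arises from at most $|\Lambda_{r_0}|$ points $y$. Hence $\Lambda_{2R}$ contains at least $cR^d$ peaks, with $c$ independent of $r$.
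\end{proof}

\appendix

\section{Background}

We collect four auxiliary facts. The first is the argument of Delyon and Souillard \cite{DelS}.

\begin{lemma}\label{lem:noatoms}
A fixed $E\in\R$ is almost surely not an eigenvalue of $H_\omega$.
\end{lemma}

\begin{proof}
Let $\Pi_\omega$ be the projection onto $\ker(H_\omega-E)$. By \eqref{evolve}, the restrictions of solutions to $\Lambda_R$ form a space of dimension at most $CR^{d-1}$. Hence $\tr(\chi_{\Lambda_R}\Pi_\omega)\le CR^{d-1}$. By stationarity, $\EE\tr(\chi_{C_n}\Pi_\omega)=0$ for all $n$.
\end{proof}

In the next lemma, two sites are adjacent if $|x-y|_\infty\le2$.

\begin{lemma}\label{lem:animals}
Suppose that the probability $\eps_0$ of Section~\ref{sec:rays} is small enough. Then, almost surely for all large $R$, every connected subset of $\Lambda_{3R}$ with at least $R$ sites has at least half of its sites in regular tiles.
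\end{lemma}

\begin{proof}
There are at most $|\Lambda_{3R}|C^n$ connected sets of size $n$, each with $2^n$ subsets. Any set of at least $n/2$ sites meets $cn$ tiles whose regularity events are independent. Here $C$ and $c$ do not depend on $\eps_0$. The probability of failure is therefore at most $|\Lambda_{3R}|\sum_{n\ge R}(2C\eps_0^c)^n$, which is summable in $R$ for small $\eps_0$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $a_j,o_j\in\{0,1\}$, $1\le j\le J$, be adapted to a filtration $(\mathcal F_j)$. Suppose that $\EE(o_j|\mathcal F_{j-1})\ge p\,\EE(a_j|\mathcal F_{j-1})$, where $0<p\le1$. Then
\[
\PP\Big(\frac p3\sum_ja_j-\sum_jo_j\ge y\Big)\le e^{-y}\qquad(y>0).
\]
\end{lemma}

\begin{proof}
For $a,o\in\{0,1\}$ we have $e^{pa/3-o}\le1+(e^{p/3}-1)a-(1-e^{-1})o$. Also $e^{p/3}-1\le(1-e^{-1})p$. So the products of the factors $e^{pa_j/3-o_j}$ form a supermartingale, and Markov's inequality applies.
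\end{proof}

Finally we describe the codes. For a positive definite Hermitian form $Q$ on $\C^N$ and a linear form $l$, put $\|l\|_Q=\max\{|l(\phi)|:Q(\phi)\le1\}$. For $l\neq0$ and a parameter $K$ there are two \emph{moves} at $l$:
\[
Q\mapsto Q+e^{2K}\frac{|l|^2}{\|l\|_Q^2},\qquad Q\mapsto Q-\frac12\,\frac{|l|^2}{\|l\|_Q^2}.
\]
They preserve positive definiteness and multiply $\det Q$ by $1+e^{2K}$ and by $\frac12$, respectively. For $l=0$ they do nothing.

A \emph{code} is a non-decreasing list of indices in $\{1,\dots,J\}$, each marked with one of the two moves. Given linear forms $l_1,\dots,l_J$, start from $Q_0=|\cdot|^2$ and obtain $Q_j$ from $Q_{j-1}$ by performing at $l_j$ the moves listed with index $j$. For a fixed code, $Q_j$ depends only on $l_1,\dots,l_j$. The number of codes with at most $h$ moves is at most
\[
2^h\binom{J+h}h\le\big(2e(1+J/h)\big)^h.
\]

\begin{lemma}\label{lem:track}
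Let $K\ge2$, $T\ge1$, $\|l_j\|\le e^T$ and $|\phi|^2\le N$. There is a code with at most $10NT/K$ moves such that, for all $j$, we have $Q_j(\phi)\le5NT$ and
\begin{equation}\label{tracking}
e^{-K}|l_j(\phi)|\le\|l_j\|_{Q_j}\le e^K\max\{|l_j(\phi)|,e^{-T}\}.
\end{equation}
\end{lemma}

\begin{proof}
At index $j$, make the first move if the right inequality fails for the current form $Q$, and the second move if the left one fails. Repeat until both hold. The quantity $\Phi=Q(\phi)-\log\det Q$ changes by at most $1-2K$ in the first case, and by at most $\log2-\frac12e^{2K}$ in the second. So after $h$ moves, $\Phi\le N-Kh$.

Each move increases $\tr Q$ by at most $e^{4T}$. Therefore
\[
\log\det Q\le N\log(1+he^{4T}/N)\le4NT+h .
\]
Hence $0\le Q(\phi)\le5NT-(K-1)h$. This shows that the procedure stops, and it gives both remaining bounds.
\end{proof}

\end{document}
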